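\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{gen}{}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{Z}_{+}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Von Neumann's inequality and similarity for triples]
{Triples satisfying von Neumann's inequality and similarity to triples with a unitary dilation}
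\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two commuting Hilbert space contractions always have a unitary dilation. Parrott found three
which satisfy von Neumann's inequality and have none. We prove that in three variables this
obstruction can survive every similarity: the tridisc algebra has a contractive homomorphism
which is not completely bounded. More precisely, for any unbounded sequence
$1=\kappa_1\le\kappa_2\le\cdots$ we construct a commuting triple which satisfies von Neumann's
inequality with constant $\kappa_N$ for $N\times N$ matrix polynomials, for all $N$, and which
is not even quasisimilar to a triple with a unitary dilation. The triple consists of operator
matrices of Foguel type.
\end{abstract}

\maketitle

\section{Introduction}

Let $T=(T_1,\dots,T_d)$ be a tuple of commuting bounded operators on a complex Hilbert space
$\HH$. For a polynomial $F(z)=\sum_\mu F_\mu z^\mu$ with matrix coefficients, square or not,
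put $F(T)=\sum_\mu F_\mu\otimes T^\mu$. One says that $T$ \emph{satisfies von Neumann's
inequality} if
\begin{equation}\label{eq:vn}
\|F(T)\|\le\|F\|_\infty:=\sup\{\|F(z)\|: z\in\T^d\}
\end{equation}
for all scalar polynomials $F$. The tuple has a \emph{unitary dilation} if the operators
$T^\mu$ are the compressions to $\HH$ of the corresponding monomials in $d$ commuting
unitaries. By Arveson's theorem \cite{arveson}, this happens exactly when (\ref{eq:vn}) holds
for matrices of all sizes. By Paulsen's theorem \cite{paulsen:cb}, $T$ is jointly similar to a
tuple with a unitary dilation exactly when the matrix inequality holds up to a constant
independent of the size, that is, when $f\mapsto f(T)$ is \emph{completely bounded} on the
polydisc algebra $A(\D^d)$. Two tuples are \emph{quasisimilar} if they are intertwined, in
each of the two directions, by an injective operator with dense range.

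For $d=1$ and $d=2$ all commuting contractions have a unitary dilation (Sz.-Nagy, And\^o
\cite{ando}; see \cite{paulsen:book}). For $d=3$ they may violate (\ref{eq:vn}) (Varopoulos
\cite{varopoulos}, Crabb and Davie \cite{crabb}), and they may satisfy it without having a
dilation (Parrott \cite{parrott}). Parrott's triple does acquire a dilation after a
similarity, and this leaves the following problem. \emph{Is a tuple satisfying von Neumann's
inequality always similar to a tuple with a unitary dilation? Equivalently, is every
contractive unital homomorphism of $A(\D^d)$ into $\B(\HH)$ completely bounded?}

For smoothly bounded, finitely connected planar domains the corresponding answer is
affirmative (Douglas and Paulsen \cite{dp}), although the dilation itself can fail to exist
\cite{dm,ahr}. Homomorphisms of Parrott's type have completely bounded norms which are
controlled by $d$ and can tend to infinity with $d$ (Paulsen \cite{paulsen:alpha}), so they
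give counterexamples only with infinitely many variables. Pisier's polynomially bounded
operator \cite{pisier:jams} gives none, since it is not similar to a contraction. We know of
no counterexample in the literature for a finite value of $d$. The problem is distinct from
that of an inequality up to a constant for \emph{arbitrary} commuting contractions, for which
see \cite{bb,hartz,hw}.

Pisier's operator, like Foguel's earlier one \cite{foguel}, has the form
\begin{equation}\label{eq:foguel}
\left[\begin{array}{cc} S^* & X\\ 0 & S\end{array}\right],
\end{equation}
where $S$ is a shift. A theorem of Foias and Williams (see \cite{ccfw}) says that such a
matrix is similar to a contraction only if the commutator equation $X=S^*Z-ZS$ has a bounded
solution, and it is then similar to $S^*\oplus S$. Badea \cite{badea} translated this
condition into growth and nearness conditions. In one variable, then, a matrix
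(\ref{eq:foguel}) which satisfies (\ref{eq:vn}) is similar to its diagonal part.

We show here that commuting triples of the form (\ref{eq:foguel}) behave differently, and that
the problem above has a negative answer for $d=3$, hence for every $d\ge3$. In view of
And\^o's theorem, this settles it for all $d$.

The first form of the result (Theorem \ref{thm:matrices}) is finite dimensional. Given $N$,
we find nilpotent commuting triples of matrices which satisfy (\ref{eq:vn}) whenever $F$ has
at most $N$ rows or at most $N$ columns, and for which the ratio $\|F(T)\|/\|F\|_\infty$ is
as large as we please for some larger $F$.

The second form (Theorem \ref{thm:main}) shows that no growth condition weaker than the one in
Paulsen's theorem is sufficient, even for quasisimilarity. For any unbounded sequence
$1=\kappa_1\le\kappa_2\le\cdots$ there is a triple which satisfies (\ref{eq:vn}) up to the
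factor $\kappa_N$ whenever $F$ has at most $N$ rows or at most $N$ columns, for all $N$, and
which is not quasisimilar to any triple with a unitary dilation. The analogous passage from
similarity to quasisimilarity for Foguel's theorem was made, by different means, by M\"uller
and Tomilov \cite{mt}.

Several ingredients have earlier sources. A sum of Hankel-type pieces at lacunary
frequencies, with noncommuting coefficients, is the scheme of Pisier \cite{pisier:jams} (see
also \cite{dapa}). The use of large random matrices to separate a fixed matrix level from the
completely bounded norm comes from \cite{ht,pisier:degree}. Our three orderings of the
frequencies are permutations with short common subsequences, of the kind constructed in
\cite{bbh}. The new point is how the constant in (\ref{eq:vn}) is kept equal to one. For this
we need estimates which are uniform over all positive pluriharmonic weights on $\T^3$, and we
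obtain them from exact orthogonality relations by cutting the frequency boxes along a binary
tree. The only nonelementary results used in the construction are the two quoted in Lemma
\ref{lem:free}.

Section 2 introduces the triples and a criterion for (\ref{eq:vn}). The combinatorial
construction is carried out in Section 3, and the estimates which it yields are proved in
Section 4. The two theorems are deduced in Section 5. The last section returns to the
commutator equation.

\section{Triples of Foguel type}

From now on $d=3$. We order $\Z^3$ coordinatewise and write $e_1,e_2,e_3$ for its standard
basis. Two subsets of $\Z^3$ are \emph{incomparable} if no point of one is comparable with a
point of the other. A \emph{down-set} is a set $D\subset\N^3$ such that
$0\le\beta\le\alpha\in D$ implies $\beta\in D$. All intervals are intervals of integers, and a
\emph{box} is a product of three finite, possibly empty, intervals. For a vector-valued
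trigonometric polynomial $x=\sum x_\alpha z^\alpha$ we put
$$P_Ex=\sum_{\alpha\in E}x_\alpha z^\alpha,\qquad x^\vee=\sum_\alpha x_\alpha z^{-\alpha}.$$
The word polynomial, used alone, means analytic polynomial, and its coefficients of index
outside $\N^3$ are zero. The \emph{width} of an $a\times b$ matrix polynomial is $\min(a,b)$.

\begin{dfn}
A $q\times q$ matrix polynomial $G$ is \emph{accretive} if $u=G+G^*\ge0$ on $\T^3$. In this
case, for a Hilbert space $\EE$ and trigonometric polynomials $x,y$ with values in
$\C^q\otimes\EE$, we set
\begin{equation}\label{eq:form}
\ip{x}{y}_G=\int_{\T^3}\ip{(u\otimes I)x}{y}
=\sum_{\alpha,\beta}\ip{(\hat u(\beta-\alpha)\otimes I)x_\alpha}{y_\beta},
\end{equation}
and $\|x\|_G=\ip{x}{x}_G^{1/2}$. We also put $G^\sharp(z)=\sum_\mu G_\mu^*z^\mu$.
\end{dfn}

Since $G^\sharp(z)+G^\sharp(z)^*=u(\bar z)$, the polynomial $G^\sharp$ is accretive too, and
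$\|y\|_{G^\sharp}=\|y^\vee\|_G$. Multiplication by a monomial preserves $\|\cdot\|_G$. The main
example is
$$G_F=\left[\begin{array}{cc} I/2 & F\\ 0 & I/2\end{array}\right],\qquad \|F\|_\infty<1,$$
for which $u\ge(1-\|F\|_\infty)I$.

\begin{lem}\label{lem:orth}
Let $G$ be accretive.

{\rm (a)} If $x$ and $y$ have incomparable Fourier supports, then $\ip{x}{y}_G=0$.

{\rm (b)} Let $C_1,\dots,C_r\subset\N^3$ be pairwise incomparable boxes. There are finite
down-sets $D^+\supset\bigcup_j C_j$ and $D^-$, which do not depend on $G$, such that for all $x$
$$\sum_j\|P_{C_j}x\|_G^2\le 2\|P_{D^+}x\|_G^2+2\|P_{D^-}x\|_G^2 .$$
\end{lem}

\begin{proof}
Part (a) follows from (\ref{eq:form}), because $\hat u$ is supported in $\N^3\cup(-\N^3)$.

For (b), let $E=\bigcup_jC_j$. If $\beta\le\alpha\le\beta'$ with $\beta,\beta'\in E$, then
$\beta$ and $\beta'$ lie in the same box, so $\alpha\in E$. Hence, if $D^+$ is the smallest
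down-set containing $E$, then $D^-=D^+\setminus E$ is a down-set as well. By (a), the
left-hand side equals $\|P_Ex\|_G^2=\|P_{D^+}x-P_{D^-}x\|_G^2$.
\end{proof}

\begin{dfn}
A \emph{weight} is a function $w=\sum_j a_j\one_{D_j}$ on $\N^3$, where the $D_j$ are finitely
or countably many down-sets, $a_j>0$ and $\sum a_j<\infty$. We denote by $H_w(\EE)$ the
Hilbert space obtained from the $\EE$-valued polynomials, with the seminorm
$$\|x\|_w^2=\sum_\alpha w(\alpha)\|x_\alpha\|^2,$$
by factoring out the null vectors and completing. Since $w$ is nonincreasing, multiplication
by $z_k$ defines a contraction $S_k$ on $H_w(\EE)$. We write $S=(S_1,S_2,S_3)$ and
$S^*=(S_1^*,S_2^*,S_3^*)$. For accretive $G$ we put
$$Q_{w,G}(x)=\sum_j a_j\|P_{D_j}x\|_G^2 .$$
\end{dfn}

\begin{lem}\label{lem:real}
For accretive $G$ and for polynomials $x,y$ with values in $\C^q\otimes\EE$,
$$2\re\ip{G(S)x}{x}_w=Q_{w,G}(x),\qquad 2\re\ip{G(S^*)y}{y}_w=Q_{w,G^\sharp}(y).$$
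\end{lem}

\begin{proof}
If $D$ is a down-set, then $P_D(Gx)=P_D(GP_Dx)$. Therefore
$$\ip{G(S)x}{x}_w=\sum_ja_j\ip{P_{D_j}(Gx)}{P_{D_j}x}_{L^2}
=\sum_ja_j\ip{GP_{D_j}x}{P_{D_j}x}_{L^2},$$
which gives the first formula. The second one follows from $G(S^*)=G^\sharp(S)^*$.
\end{proof}

By a \emph{derivation} on $H_w(\EE)$ we mean a linear map $\delta$ from the scalar polynomials
into $\B(H_w(\EE))$ such that $\delta(fg)=f(S^*)\delta(g)+\delta(f)g(S)$. It is applied to
matrix polynomials entry by entry. A derivation determines a commuting triple $R=R(\delta)$
on $H_w(\EE)\oplus H_w(\EE)$ by the formula
\begin{equation}\label{eq:R}
f(R)=\left[\begin{array}{cc} f(S^*) & \delta(f)\\ 0 & f(S)\end{array}\right].
\end{equation}

\begin{lem}\label{lem:crit}
Let $\|F\|_\infty<1$ and $G=G_F$. If
$$|\ip{\delta(G)x}{y}_w|\le Q_{w,G}(x)^{1/2}\,Q_{w,G^\sharp}(y)^{1/2}$$
for all polynomials $x,y$, then $\|F(R)\|\le1$. In particular, $S$ and $S^*$ satisfy
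{\rm(\ref{eq:vn})} for all matrix polynomials.
\end{lem}

\begin{proof}
By Lemma \ref{lem:real}, the quadratic form of $G(R)+G(R)^*$ at $y\oplus x$ is
$$Q_{w,G^\sharp}(y)+2\re\ip{\delta(G)x}{y}_w+Q_{w,G}(x)\ge0 .$$
On the other hand,
$$G(R)+G(R)^*=\left[\begin{array}{cc} I & F(R)\\ F(R)^* & I\end{array}\right],$$
and this is positive only if $\|F(R)\|\le1$. For the last assertion take $\delta=0$.
\end{proof}

Our derivations will be sums of the following elementary ones.

\begin{dfn}
Let $\gamma\in\N^3$ and $B=\{\alpha:0\le\alpha\le\gamma\}$. A \emph{half} of $B$ is a down-set
$\Omega\subset B$ which contains exactly one of $\alpha$ and $\gamma-\alpha$, for each
$\alpha\in B$. For a matrix polynomial $F$ and vector-valued polynomials $x,y$ of suitable
sizes, put
\begin{equation}\label{eq:Delta}
\Delta(F;x,y)=\sum_{\alpha,\beta\in\Omega}\ip{(F_{\gamma-\alpha-\beta}\otimes I)x_\alpha}{y_\beta}.
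\end{equation}
\end{dfn}

The constant term of $F$ does not occur in this sum, and
\begin{equation}\label{eq:sym}
\overline{\Delta(F;x,y)}=\Delta(F^\sharp;y,x).
\end{equation}

\begin{lem}\label{lem:der}
Suppose that $w>0$ on $\Omega$, and let $U\in\B(\EE)$ act on the coefficients of polynomials.
Then $\ip{\delta(f)x}{y}_w=\Delta(f;Ux,y)$ defines a derivation on $H_w(\EE)$.
\end{lem}

\begin{proof}
The form is bounded because $\Omega$ is finite and $w>0$ there. It is enough to test the
derivation identity on $f=z^\mu$, $g=z^{\mu'}$, $x=z^\alpha v$ and $y=z^\beta v'$. All three
terms vanish unless $\alpha+\beta+\mu+\mu'=\gamma$. In that case the identity reduces to
$$\one_\Omega(\alpha)\one_\Omega(\beta)
=\one_\Omega(\alpha)\one_\Omega(\beta+\mu)+\one_\Omega(\alpha+\mu')\one_\Omega(\beta).$$
Exactly one of $\beta+\mu$ and $\alpha+\mu'$ belongs to $\Omega$. In the first case
$\beta\in\Omega$ and both sides equal $\one_\Omega(\alpha)$. In the second case
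$\alpha\in\Omega$ and both sides equal $\one_\Omega(\beta)$.
\end{proof}

\section{Three orders on a binary tree}

Fix an integer $m\ge1$ and set
$$h=3m,\qquad n=2^h=8^m .$$
For $0\le l\le h$ let $\TT_l=\{0,1\}^l$. The $n$ words in $\LL_m=\TT_h$ are called
\emph{leaves}. We write $i|l$ for the initial segment of length $l$ of the leaf $i$, and we
say that $i$ \emph{extends} $i|l$.

For $k\in\{1,2,3\}$ and a leaf $i=i_1\cdots i_h$, replace $i_j$ by $1-i_j$ at the positions
$j\equiv k\pmod 3$. Let $\pi_k(i)\in[0,n)$ be the integer whose binary expansion, starting
with the most significant digit, is the resulting word. Each $\pi_k$ is a bijection. Put
$$I_k(i)=\big[\,2^{n+\pi_k(i)},\,2^{n+\pi_k(i)+1}\big),\qquad
\gamma_i=\big(\max I_1(i),\max I_2(i),\max I_3(i)\big).$$
The reflection $t\mapsto\max I_k(i)-t$ exchanges $I_k(i)$ with $[0,\min I_k(i))$. It follows
that
$$\Omega_i=\{\alpha: 0\le\alpha\le\gamma_i,\ \alpha_k\in I_k(i)\text{ for at most one }k\}$$
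is a half of $B_i=\{\alpha:0\le\alpha\le\gamma_i\}$. We denote the corresponding form
(\ref{eq:Delta}) by $\Delta_i$.

For fixed $k$ the intervals $I_k(i)$, $i\in\LL_m$, are pairwise disjoint. They remain so when
$m$ varies, because the exponents $n+\pi_k(i)$ lie in $[8^m,2\cdot8^m)$.

\begin{lem}\label{lem:select}
Let $i\in\LL_m$, $j\in\LL_{m'}$ and $\mu\in I_1(i)\times I_2(i)\times I_3(i)$. If $v\in\EE$ is
regarded as a constant polynomial, then
$$\Delta_j(z^\mu;x,v)=\begin{cases}\ip{x_{\gamma_i-\mu}}{v}&\text{if }j=i,\\ 0&\text{otherwise.}\end{cases}$$
\end{lem}

\begin{proof}
The left-hand side is $\ip{x_{\gamma_j-\mu}}{v}$ if $\gamma_j-\mu\in\Omega_j$, and zero
otherwise. The condition $\gamma_j-\mu\in\Omega_j$ holds for $j=i$. Conversely, it implies that
$\mu_k\in I_k(j)$ for two values of $k$, which forces $j=i$.
\end{proof}

For $\nu\in\TT_l$ with $l\ge1$, let $I_k(\nu)$ be the union of the $I_k(i)$ over the leaves
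extending $\nu$. This is an interval. For the empty word put $I_k(\emptyset)=[0,2^{2n})$.

\begin{dfn}
Let $c\in\{1,2,3\}$. The \emph{$c$-colour} of a word $\nu$ is the list of its digits at the
positions $j\equiv c\pmod3$. The \emph{$c$-pillar} of $\nu$ is
$$\Pi_c(\nu)=\{\alpha\in\Z^3:\alpha_k\in I_k(\nu)\text{ for both }k\ne c\}.$$
\end{dfn}

\begin{lem}\label{lem:colour}
Distinct words of the same length and the same $c$-colour have incomparable $c$-pillars.
\end{lem}

\begin{proof}
Let $\{a,b,c\}=\{1,2,3\}$. The first position at which the two words $\nu,\nu'$ differ is
congruent to $a$ or to $b$. The digit there is therefore changed in exactly one of $\pi_a$ and
$\pi_b$. After exchanging $\nu$ and $\nu'$ if necessary, $I_a(\nu)$ lies entirely to the left
of $I_a(\nu')$, while $I_b(\nu)$ lies entirely to the right of $I_b(\nu')$.
\end{proof}

For each $c$, the words of $\TT_{l-1}$ have at most $2^{\lceil(l-1)/3\rceil}$ different
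$c$-colours, and the leaves extending a given word of $\TT_l$ have at most
$$\chi_l=2^{\lceil(h-l)/3\rceil}$$
different $c$-colours. The product of these two numbers satisfies
\begin{equation}\label{eq:count}
2^{\lceil(l-1)/3\rceil}\chi_l\le2^{m+1}\qquad(1\le l\le h).
\end{equation}
Thus it is of order $n^{1/3}$, and the construction will succeed because $1/3<1/2$.

We now cover each $\Omega_i$ by boxes which are shared among many leaves. Let $\nu\in\TT_l$
with $1\le l\le h$, and let $\nu^-$ be $\nu$ without its last digit. Consider the three
consecutive intervals
\begin{gather*}
J_k^0(\nu)=[0,\min I_k(\nu^-)),\qquad J_k^1(\nu)=[\min I_k(\nu^-),\min I_k(\nu)),\\
J_k^2(\nu)=I_k(\nu).
\end{gather*}
Let $\Sigma$ be the set of those $s\in\{0,1,2\}^3$ which have at most one entry $0$ and at most
one entry $2$. It has $13$ elements. For $s\in\Sigma$ put
$$C(\nu,s)=J_1^{s_1}(\nu)\times J_2^{s_2}(\nu)\times J_3^{s_3}(\nu),$$
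and fix indices $c(s)$ and $c'(s)$ such that $s_k\ge1$ for $k\ne c(s)$ and $s_k\le1$ for
$k\ne c'(s)$.

\begin{lem}\label{lem:boxes}
Let $s\in\Sigma$, $1\le l\le h$, $\nu\in\TT_l$ and $i\in\LL_m$.

{\rm (a)} We have $C(\nu,s)\subset\Pi_{c(s)}(\nu^-)$.

{\rm (b)} If $\alpha\in C(i|l,s)$ and $k\ne c'(s)$, then $0\le\alpha_k<\min I_k(i)$.
Consequently, $\gamma_i-C(i|l,s)\subset\Pi_{c'(s)}(i)$.

{\rm (c)} The function $\psi_i=\sum_{l=1}^h\sum_{s\in\Sigma}\one_{C(i|l,s)}$ agrees with
$\one_{\Omega_i}$ on $B_i$.
\end{lem}

\begin{proof}
Part (a) holds because $J_k^1(\nu)\cup J_k^2(\nu)\subset I_k(\nu^-)$. Part (b) holds because
$\min I_k(i|l)\le\min I_k(i)$.

For (c), let $\alpha\in B_i$, and let $r_l$ be the number of indices $k$ with
$\alpha_k\in I_k(i|l)$. Then $3=r_0\ge r_1\ge\dots\ge r_h$, and $\alpha\in\Omega_i$ means that
$r_h\le1$. Since $\alpha_k\le\max I_k(i|l)$, for each $l\ge1$ there is a unique
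$s\in\{0,1,2\}^3$ with $\alpha_k\in J_k^{s_k}(i|l)$ for all $k$. This $s$ has $3-r_{l-1}$
entries $0$ and $r_l$ entries $2$. Hence $s\in\Sigma$ if and only if $r_{l-1}\ge2$ and
$r_l\le1$. That happens for exactly one $l$ if $r_h\le1$, and for no $l$ otherwise.
\end{proof}

\begin{prop}\label{prop:weight}
There is a finitely supported weight $w_m$, positive on every $\Omega_i$, such that
$w_m(0)\le624\,m\,2^m$ and
\begin{equation}\label{eq:dom}
\sum_{l=1}^h\sum_{s\in\Sigma}\chi_l\sum_{\nu\in\TT_l}\|P_{C(\nu,s)}x\|_G^2\le Q_{w_m,G}(x)
\end{equation}
for every accretive $G$ and every polynomial $x$.
\end{prop}

\begin{proof}
Fix $l$ and $s$. Sort the words $\nu\in\TT_l$ into classes according to the last digit of
$\nu$ and the $c(s)$-colour of $\nu^-$. There are at most $2\cdot2^{\lceil(l-1)/3\rceil}$
classes. Within a class the words $\nu^-$ are distinct, so the boxes $C(\nu,s)$ are pairwise
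incomparable, by Lemmas \ref{lem:colour} and \ref{lem:boxes}(a). Lemma \ref{lem:orth}(b)
provides two down-sets $D^\pm$ for this class.

Let $w_m$ be the sum of the functions $2\chi_l(\one_{D^+}+\one_{D^-})$ over all $l$, all $s$
and all classes. Then (\ref{eq:dom}) holds by Lemma \ref{lem:orth}(b). The weight is positive
on all the boxes $C(\nu,s)$, hence on each $\Omega_i$. Finally, (\ref{eq:count}) gives
$w_m(0)\le h\cdot13\cdot2\cdot4\cdot2^{m+1}=624\,m\,2^m$.
\end{proof}

\section{Row and column estimates}

We keep the notation of the previous section and abbreviate $Q_{w_m,G}$ to $Q_G$. Sums over
$i$ run over the $n$ leaves. The next result is the heart of the proof. Its constant grows
like $\log n$, and it does not depend on $G$ or on the size of $G$.

\begin{prop}\label{prop:rowcol}
Let $G$ be an accretive $q\times q$ matrix polynomial. For all $\C^q$-valued polynomials
$x,y,x_i,y_i$ $(i\in\LL_m)$,
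\begin{align}
\Big|\sum_i\Delta_i(G;x,y_i)\Big|&\le39m\;Q_G(x)^{1/2}\Big(\sum_iQ_{G^\sharp}(y_i)\Big)^{1/2},\label{eq:col}\\
\Big|\sum_i\Delta_i(G;x_i,y)\Big|&\le39m\;\Big(\sum_iQ_G(x_i)\Big)^{1/2}Q_{G^\sharp}(y)^{1/2}.\label{eq:row}
\end{align}
\end{prop}

\begin{proof}
By (\ref{eq:sym}), the inequality (\ref{eq:row}) is (\ref{eq:col}) for $G^\sharp$. So it
suffices to prove (\ref{eq:col}). We first claim that
\begin{equation}\label{eq:split}
\Delta_i(G;x,y)=\sum_{l,s}\sum_{l',s'}
\big\langle P_{C(i|l,s)}x,\;z^{\gamma_i}(P_{C(i|l',s')}y)^\vee\big\rangle_G .
\end{equation}
By (\ref{eq:form}), the right-hand side equals
$$\sum_{\alpha,\beta}\psi_i(\alpha)\psi_i(\beta)\ip{\hat u(\gamma_i-\alpha-\beta)x_\alpha}{y_\beta}.$$
Let $\alpha\in C(i|l,s)$ and $\beta\in C(i|l',s')$. Among the three indices there is one, say
$k$, which differs from both $c'(s)$ and $c'(s')$. By Lemma \ref{lem:boxes}(b),
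$$\alpha_k+\beta_k\le2\min I_k(i)-2<\max I_k(i).$$
Thus $\mu=\gamma_i-\alpha-\beta$ has a strictly positive coordinate, and so
$\hat u(\mu)=G_\mu$. This coefficient vanishes unless $\mu\ge0$. If $\mu\ge0$, then
$\alpha,\beta\in B_i$, where $\psi_i=\one_{\Omega_i}$. This proves (\ref{eq:split}).

Now fix $(l,s)$ and $(l',s')$, and put $g_i=z^{\gamma_i}(P_{C(i|l',s')}y_i)^\vee$. By Lemma
\ref{lem:boxes}(b), the Fourier support of $g_i$ lies in the pillar $\Pi_{c'(s')}(i)$. By
Lemmas \ref{lem:colour} and \ref{lem:orth}(a), those $g_i$ whose indices have a given
$c'(s')$-colour are pairwise orthogonal for $\ip{\cdot}{\cdot}_G$. At most $\chi_l$ colours
occur among the leaves extending a word $\nu\in\TT_l$. Therefore
$$\Big\|\sum_{i:\,i|l=\nu}g_i\Big\|_G^2\le\chi_l\sum_{i:\,i|l=\nu}\|g_i\|_G^2 .$$
By the Cauchy--Schwarz inequality,
$$\Big|\sum_i\ip{P_{C(i|l,s)}x}{g_i}_G\Big|
=\Big|\sum_{\nu\in\TT_l}\Big\langle P_{C(\nu,s)}x,\sum_{i:\,i|l=\nu}g_i\Big\rangle_G\Big|
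\le a_{l,s}\,b_{l',s'},$$
where
$$a_{l,s}^2=\chi_l\sum_{\nu\in\TT_l}\|P_{C(\nu,s)}x\|_G^2,\qquad
b_{l',s'}^2=\sum_i\|P_{C(i|l',s')}y_i\|_{G^\sharp}^2 .$$
From (\ref{eq:dom}), used for $G$ and for $G^\sharp$, we get $\sum a_{l,s}^2\le Q_G(x)$ and
$\sum b_{l',s'}^2\le\sum_iQ_{G^\sharp}(y_i)$. There are $13h=39m$ pairs $(l,s)$. Summing over
$(l,s)$ and $(l',s')$, and using Cauchy--Schwarz once more, we obtain (\ref{eq:col}).
\end{proof}

The two estimates are combined by means of the following known fact. For operators
$L_1,\dots,L_n$ write
$$\|L\|_{rc}=\max\Big\{\Big\|\sum L_i^*L_i\Big\|^{1/2},\Big\|\sum L_iL_i^*\Big\|^{1/2}\Big\}.$$

\begin{lem}\label{lem:free}
Given $n,r\ge1$, there are an integer $p$ and unitary $p\times p$ matrices $U_1,\dots,U_n$
such that $\|\sum U_i\otimes L_i\|\le3\|L\|_{rc}$ for all Hilbert space operators
$L_1,\dots,L_n$ of rank at most $r$.
\end{lem}

\begin{proof}
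The ranges of the $L_i$ span a space of dimension at most $nr$, and so do those of the
$L_i^*$. We may therefore assume that $L_i\in M_{nr}(\C)$. Let $\lambda_1,\dots,\lambda_n$ be
the generators of the free group in its left regular representation. Haagerup and Pisier
\cite[Proposition 1.1]{hp} proved that
$$\Big\|\sum\lambda_i\otimes L_i\Big\|\le2\|L\|_{rc}.$$
Collins and Male \cite{cm} proved that independent Haar unitaries $U_i^{(p)}\in M_p(\C)$
satisfy, almost surely, $\|P(U^{(p)})\|\to\|P(\lambda)\|$ for every noncommutative
$*$-polynomial $P$. Fix one such sequence. It defines a $*$-homomorphism from
$C^*(\lambda_1,\dots,\lambda_n)$ into $\prod_pM_p/\bigoplus_pM_p$, which is completely
contractive. Hence $\limsup_p\|\sum U_i^{(p)}\otimes L_i\|\le2\|L\|_{rc}$ for each $L$.

Take a finite $\frac1{2n}$-net in the unit sphere of $\|\cdot\|_{rc}$, and choose $p$ such that
$\|\sum U_i^{(p)}\otimes L_i\|\le5/2$ on this net. Since
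$\|\sum U_i^{(p)}\otimes L_i\|\le n\|L\|_{rc}$ for every $L$, the bound $3$ holds on the whole
sphere.
\end{proof}

\begin{prop}\label{prop:twist}
For every $N\ge1$ there are an integer $p$ and unitary $p\times p$ matrices $U_i$,
$i\in\LL_m$, with the following properties.

{\rm (a)} $\|\sum_i\zeta_i\overline{U_i}\|\le3\sqrt n$ for all $\zeta_i\in\T$.

{\rm (b)} Let $\EE=\C^p\otimes\EE_0$, with the $U_i$ acting on the first factor. Let
$\|F\|_\infty<1$ and $G=G_F$. Then, for all polynomials $x,y$,
\begin{equation}\label{eq:twist}
\Big|\sum_i\Delta_i(G;U_ix,y)\Big|\le M\,Q_G(x)^{1/2}Q_{G^\sharp}(y)^{1/2},
\end{equation}
where $M=117m$ if $F$ has width at most $N$, and $M=39m\sqrt n$ in general.

{\rm (c)} With the same values of $M$, every matrix polynomial $F$ satisfies
$$\Big|\sum_i\Delta_i(F;U_ix,y)\Big|\le M\|F\|_\infty\|x\|_{w_m}\|y\|_{w_m}.$$
\end{prop}

\begin{proof}
The space $H=H_{w_m}(\C)$ is finite dimensional. Take the matrices of Lemma \ref{lem:free} for
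$r=N\dim H$. Part (a) is the case of scalar $L_i$.

For (b), let $q$ be the size of $G$, and consider the following operators on $\C^q\otimes H$:
$$A_1=G(S)+G(S)^*,\qquad A_2=G(S^*)+G(S^*)^*.$$
By Lemma \ref{lem:real} their quadratic forms are $Q_G$ and $Q_{G^\sharp}$, and both operators
are at least $(1-\|F\|_\infty)I$. Let $\Gamma_i$ be the operator whose form is
$\Delta_i(G;\cdot,\cdot)$, and put $L_i=A_2^{-1/2}\Gamma_iA_1^{-1/2}$. Proposition
\ref{prop:rowcol} says precisely that $\|L\|_{rc}\le39m$. The inequality (\ref{eq:twist}) holds
with $M=\|\sum U_i\otimes L_i\|$, and this norm is always at most $\sqrt n\,\|L\|_{rc}$. The
constant diagonal blocks of $G$ do not contribute to $\Gamma_i$. So, if $F$ has at most $N$
rows or at most $N$ columns, then $\Gamma_i$ has rank at most $r$, and Lemma \ref{lem:free}
gives $\|\sum U_i\otimes L_i\|\le117m$.

For (c) we may assume that $\|F\|_\infty<1$. Apply (b) to $0\oplus x$ and $y\oplus0$. The
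diagonal blocks of $G+G^*$ are identities, so $Q_G(0\oplus x)=\|x\|_{w_m}^2$ and
$Q_{G^\sharp}(y\oplus0)=\|y\|_{w_m}^2$.
\end{proof}

\section{Perturbations of $S^*\oplus S$}

\begin{thm}[matrices]\label{thm:matrices}
For all $m,N\ge1$ there is a triple $T$ of commuting nilpotent matrices with the following
properties.

{\rm (a)} $\|F(T)\|\le\|F\|_\infty$ for every matrix polynomial $F$ of width at most $N$.

{\rm (b)} There is a nonzero matrix polynomial $\Phi$, of degree less than $2^{2\cdot8^m}$ in
each variable, such that
$$\|\Phi(T)\|\ge10^{-6}\,\frac{2^{m/2}}{m^2}\,\|\Phi\|_\infty .$$
\end{thm}

\begin{proof}
Let the $U_i$ be as in Proposition \ref{prop:twist}, and let $\EE=\C^p$. By Lemma
\ref{lem:der}, the formula
$$\ip{\delta(f)x}{y}_{w_m}=\frac1{117m}\sum_i\Delta_i(f;U_ix,y)$$
defines a derivation on the finite dimensional space $H_{w_m}(\EE)$. Put $T=R(\delta)$. These
matrices are nilpotent because the $S_k$ are. Part (a) follows from (\ref{eq:twist}) and Lemma
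\ref{lem:crit}.

Let $\Phi(z)=\sum_i\overline{U_i}\,z^{\gamma_i}$, so that $\|\Phi\|_\infty\le3\sqrt n$. If
$(\xi_a)$ is the standard basis of $\C^p$, the unit vector
$\omega=p^{-1/2}\sum_a\xi_a\otimes\xi_a$ is fixed by each $\overline{U_i}\otimes U_i$. Regard
$\omega$ as a constant polynomial. Then $\|\omega\|_{w_m}^2=w_m(0)$, and Lemma
\ref{lem:select} gives
$$\ip{\delta(\Phi)\omega}{\omega}_{w_m}
=\frac1{117m}\sum_i\ip{(\overline{U_i}\otimes U_i)\omega}{\omega}=\frac n{117m}.$$
Since $\delta(\Phi)$ is a corner of $\Phi(T)$, we conclude that
$$\frac{\|\Phi(T)\|}{\|\Phi\|_\infty}\ge\frac{\sqrt n}{351\,m\,w_m(0)}
\ge\frac{2^{m/2}}{351\cdot624\,m^2}.\qedhere$$
\end{proof}

The direct sum over $m$ of these triples satisfies von Neumann's inequality and is not similar
to a triple with a unitary dilation. To rule out quasisimilarity as well, we place all the
perturbations on a single space and then pass to an invariant subspace which has a small
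commutant.

\begin{thm}[arbitrarily slow growth]\label{thm:main}
Let $1=\kappa_1\le\kappa_2\le\cdots$ be an unbounded sequence. There is a triple $T$ of
commuting contractions on a separable Hilbert space with the following properties.

{\rm (a)} For every $N$ and every matrix polynomial $F$ of width at most $N$,
$$\|F(T)\|\le\kappa_N\|F\|_\infty .$$
In particular, $T$ satisfies von Neumann's inequality.

{\rm (b)} Let $T'$ be a triple with a unitary dilation, and let $W',W''$ be bounded operators
such that $W'T_k=T_k'W'$ and $T_kW''=W''T_k'$ for $k=1,2,3$. Then $W''W'$ does not have dense
range. In particular, $T$ is not quasisimilar to $T'$.
\end{thm}

\begin{proof}
The proof is divided into five steps.

\begin{gen}{\bf The derivation.}
Choose integers $1\le N_1<N_2<\cdots$ such that
$$\kappa_{N_m}\ge1+\sum_{j\le m}8^{j/2}.$$
For each $m$, apply Proposition \ref{prop:twist} with $N=N_m$ to obtain unitary matrices
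$U_i$, $i\in\LL_m$, of size $p_m$. Let $\EE=\ell^2$. For each $m$ fix a unitary identification
of $\EE$ with $\C^{p_m}\otimes\ell^2$, through which these matrices act on $\EE$. Put
$$\theta_m=\frac1{624\,m^3\,2^m},\qquad\varepsilon_m=\frac{\theta_m}{117m},\qquad
w=1+\sum_{m\ge1}\theta_mw_m .$$
Since $\theta_mw_m(0)\le m^{-2}$, the function $w$ is a weight with $1\le w\le3$. Thus
$H=H_w(\EE)$ is the $\EE$-valued Hardy space of the tridisc, with an equivalent norm. Define
derivations $\delta_m$ on $H$ by
$$\ip{\delta_m(f)x}{y}_w=\varepsilon_m\sum_{i\in\LL_m}\Delta_i(f;U_ix,y).$$
We have $\|x\|_{w_m}^2\le w_m(0)\|x\|_w^2$. So Proposition \ref{prop:twist}(c) gives
$\|\delta_m(f)\|\le m^{-2}\|f\|_\infty$ for scalar $f$, and
\begin{equation}\label{eq:crude}
\|\delta_m(F)\|\le8^{m/2}\|F\|_\infty
\end{equation}
for all matrix polynomials. The series $\delta(f)=\sum_m\delta_m(f)$ therefore converges in
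norm and defines a derivation. Let $R=R(\delta)$.
\end{gen}

\begin{gen}{\bf The inequality for $R$.}
Let $F$ have width at most $N$ and $\|F\|_\infty<1$, and put $G=G_F$. Let $\delta'$ be the sum
of those $\delta_m$ for which $N_m\ge N$. By (\ref{eq:twist}) and the Cauchy--Schwarz
inequality,
\begin{align*}
|\ip{\delta'(G)x}{y}_w|&\le\sum_m\theta_m\,Q_{w_m,G}(x)^{1/2}Q_{w_m,G^\sharp}(y)^{1/2}\\
&\le Q_{w,G}(x)^{1/2}Q_{w,G^\sharp}(y)^{1/2}.
\end{align*}
Lemma \ref{lem:crit} shows that $\|F(R(\delta'))\|\le1$. Using (\ref{eq:crude}) for the
remaining terms, we get
$$\|F(R)\|\le1+\sum_{m:\,N_m<N}8^{m/2}\le\kappa_N .$$
Hence (a) holds for $R$, and for the restriction of $R$ to any invariant subspace.
\end{gen}

\begin{gen}{\bf The triple $T$.}
Let $V$ be the unilateral shift of multiplicity one on $\EE=\ell^2$, and let
$$\MM=\{x\in H: x_0=0,\ x_{e_2}=Vx_{e_1},\ x_{e_3}=V^*x_{e_1}\}.$$
This closed subspace contains every element of $H$ vanishing to order two at the origin, so it
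is invariant under $S$. It also contains the range of the bounded map
$$g:\EE\to H,\qquad g(v)=z_1v+z_2Vv+z_3V^*v .$$
Let $T$ be the restriction of $R$ to the invariant subspace $H\oplus\MM$. It satisfies (a).
\end{gen}

\begin{gen}{\bf The commutant of $T$.}
Let $W=[W_{ab}]_{a,b=1,2}$ be an operator on $H\oplus\MM$ which commutes with $T$. Then
$W_{21}S_1^*=S_1W_{21}$. Each polynomial is annihilated by a power of $S_1^*$, and $S_1$ is
injective, so $W_{21}=0$. It follows that $A=W_{22}$ commutes with the restrictions of the
$S_k$ to $\MM$. We claim that there is a scalar $\tau$ such that
\begin{equation}\label{eq:tau}
(Ax)_{e_1}=\tau x_{e_1}\qquad(x\in\MM).
\end{equation}

For $v\in\EE$ we have $z_2^2A(z_1^2v)=z_1^2A(z_2^2v)$. Hence $A(z_1^2v)=z_1^2\Psi(v)$ for a
power series $\Psi(v)$. Its constant term is $\Psi_0v$, where $\Psi_0\in\B(\EE)$. If $x\in\MM$
is a polynomial, then
$$z_1^2Ax=A(z_1^2x)=\sum_\alpha z^\alpha A(z_1^2x_\alpha)=z_1^2\sum_\alpha z^\alpha\Psi(x_\alpha).$$
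Since $x_0=0$, this gives $(Ax)_{e_k}=\Psi_0x_{e_k}$ for $k=1,2,3$. Taking $x=g(v)$, and using
that $Ax\in\MM$, we see that $\Psi_0$ commutes with $V$ and with $V^*$. The shift is
irreducible, so $\Psi_0=\tau I$. Polynomials are dense in $\MM$, and (\ref{eq:tau}) follows.
\end{gen}

\begin{gen}{\bf Proof of (b).}
The operator $W=W''W'$ commutes with $T$. For every matrix polynomial $F$,
$$\|F(T)(I\otimes W)\|=\|(I\otimes W'')F(T')(I\otimes W')\|\le\|W''\|\,\|W'\|\,\|F\|_\infty .$$
The upper right corner of $F(T)(I\otimes W)$ is
$F(S^*)(I\otimes W_{12})+\delta(F)(I\otimes A)$, and $\|F(S^*)\|\le\|F\|_\infty$ by Lemma
\ref{lem:crit}. So there is a constant $K$ such that, for all $F$,
\begin{equation}\label{eq:cb}
\|\delta(F)(I\otimes A)\|\le K\|F\|_\infty .
\end{equation}

We apply this to
$$\Phi_m(z)=\sum_{i\in\LL_m}\overline{U_i}\,z^{\gamma_i-e_1},\qquad\|\Phi_m\|_\infty\le3\cdot8^{m/2}.$$
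The exponent $\gamma_i-e_1$ belongs to $I_1(i)\times I_2(i)\times I_3(i)$. By Lemma
\ref{lem:select},
$$\ip{\delta(z^{\gamma_i-e_1})x}{v}_w=\varepsilon_m\ip{U_ix_{e_1}}{v}
\qquad(i\in\LL_m,\ x\in H,\ v\in\EE).$$
As in the proof of Theorem \ref{thm:matrices}, there is a unit vector
$\omega\in\C^{p_m}\otimes\EE$ which is fixed by $\overline{U_i}\otimes U_i$ for all
$i\in\LL_m$. Together with (\ref{eq:tau}), this yields
$$\big\langle\delta(\Phi_m)(I\otimes A)(I\otimes g)\omega,\;\omega\big\rangle_w
=\tau\,\varepsilon_m\,8^m .$$
Now $\|g\|\le3$ and $\|\omega\|_w\le\sqrt3$, so (\ref{eq:cb}) implies
$$|\tau|\,\varepsilon_m\,8^{m/2}\le9\sqrt3\,K .$$
But $\varepsilon_m8^{m/2}=2^{m/2}/(117\cdot624\,m^4)$ tends to infinity. Hence $\tau=0$.

Since $W_{21}=0$, the range of $W$ is now contained in
$H\oplus\{x\in\MM:x_{e_1}=0\}$. This is a proper closed subspace of $H\oplus\MM$.\qedhere
\end{gen}
\end{proof}

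The sequence $(\kappa_N)$ in Theorem \ref{thm:main} cannot be bounded, by Paulsen's theorem.
The result passes at once to other domains.

\begin{cor}\label{cor:balls}
Let $Y$ be the closed unit ball of a norm on $\C^d$ for which $\C^d$ contains an isometric copy
of $\ell_\infty^3$. There is a commuting $d$-tuple which satisfies $\|f(T)\|\le\sup_Y|f|$ for
all scalar polynomials, and which is not quasisimilar to any tuple satisfying the same
inequality for all matrix polynomials. This applies to the polydiscs of dimension $d\ge3$, and
to the operator norm balls of $a\times b$ matrices with $a,b\ge3$.
\end{cor}

\begin{proof}
Let $\iota:\ell_\infty^3\to\C^d$ be a linear isometry. By the Hahn--Banach theorem it has a
left inverse $P$ of norm one. If $T$ is the triple of Theorem \ref{thm:main}, the tuple
$\iota(T)$ satisfies the scalar inequality on $Y$. Suppose it is quasisimilar to a tuple $T'$
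which satisfies the matrix inequality on $Y$. Then $P(T')$ satisfies the matrix inequality on
the tridisc, so it has a unitary dilation by Arveson's theorem. It is also quasisimilar to
$P(\iota(T))=T$, which is impossible.
\end{proof}

\section{Concluding remarks}

\begin{rmk}
Consider the triple $R$ from the proof of Theorem \ref{thm:main}, and put $X_k=\delta(z_k)$.
Each $R_k$ is a contraction, and each $S_k$ is similar to an isometry because $1\le w\le3$. By
the Foias--Williams theorem, each of the three commutator equations
$$X_k=S_k^*Z-ZS_k\qquad(k=1,2,3)$$
has a bounded solution. They have no common bounded solution. Indeed, such a solution would
make $R$ similar to $S^*\oplus S$. Then $R$ and its restriction $T$ would have completely
bounded functional calculi, contrary to Theorem \ref{thm:main} and Paulsen's theorem. Thus, for
triples, von Neumann's inequality is not a sufficient condition for solving the commutator
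equations simultaneously.
\end{rmk}

\begin{rmk}
In two variables, every matrix polynomial $\Phi$ with $\|\Phi\|_\infty<1$ can be written as
$$\Phi=A_0D_1A_1\cdots D_rA_r,$$
where the $A_j$ are constant contractions and the $D_j$ are diagonal matrices of monomials
(Blecher and Paulsen \cite{bp}). In three variables, let us allow the $D_j$ to be block
diagonal, with arbitrary polynomial blocks of norm at most one and width at most $N$, and let
$r$ be arbitrary. Evaluating at the triple of Theorem \ref{thm:matrices} shows that every such
factorization of the polynomial $\Phi$ of that theorem has
$$\prod_j\|A_j\|\ge10^{-6}\,m^{-2}\,2^{m/2}\,\|\Phi\|_\infty .$$
So test functions of bounded size do not generate the matrix-valued Schur class of the tridisc,
even up to a constant. Theorem \ref{thm:matrices} also disproves the assertion, made in
\cite{dritschel}, that $2^{d-2}$-contractive representations of $A(\D^d)$ are completely
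contractive.
\end{rmk}

\begin{rmk}
In terms of the degree $\rho$ of $\Phi$, the lower bound in Theorem \ref{thm:matrices} is of
order $(\log\rho)^{1/6}(\log\log\rho)^{-2}$. The known upper bounds for three commuting
contractions are of order $\log\rho$ (see \cite{hartz}). We have not determined the exact rate
of growth for triples satisfying von Neumann's inequality.
\end{rmk}

\end{document}
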